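\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\newtheorem{mth}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\renewcommand{\L}{\mathbb L}
\newcommand{\E}{\mathbb E}
\renewcommand{\d}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Lap}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\calE}{\mathcal E}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\qs}[1]{\left\langle #1\right\rangle}

\begin{document}
\title{The edge of the planar Coulomb gas at every temperature}
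\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60B20; 60G55; 82B21; 31A15; 81V70}
\keywords{Coulomb gas; Ward's equation; translation invariance; sum rule; Laughlin state.}

\begin{abstract}
We study microscopic limits of the planar Coulomb gas at regular boundary points of the droplet, for a $C^2$ potential and an arbitrary inverse temperature $\beta$. Every limit is shown to be invariant under translations along the boundary, to satisfy Ward's equation and the mass-one equation, and to have a density profile with the universal dipole moment $(2-\beta)/(8\beta)$. It follows that the density overshoots its bulk value when $\beta>\pi/2$, in particular for every Laughlin state.
\end{abstract}

\maketitle

The planar Coulomb gas, or $\beta$-ensemble, is the system of $n$ points $\zeta_j\in\C$ with law
\begin{equation}\label{gibbs}
\frac1{Z_n}\,e^{-\beta H_n}\prod_{j=1}^n dA(\zeta_j),\qquad
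H_n=\sum_{j\ne k}\log\frac1{|\zeta_j-\zeta_k|}+n\sum_{j=1}^nQ(\zeta_j).
\end{equation}
Here $Q$ is an external potential and $\beta>0$ is the inverse temperature. (Many authors write $\beta$ or $\Gamma$ for our $2\beta$.) When $\beta=1$, this is the law of the eigenvalues of a random normal matrix. When $Q=|\zeta|^2$ and $\beta=2,3,\ldots$, the density is the squared modulus of Laughlin's wave function for the fractional quantum Hall effect at filling $1/\beta$.

For large $n$ the points fill a compact set $S$, the droplet, with spacing of order $n^{-1/2}$. This paper is about what one sees on that scale at a point of $\d S$.

For $\beta=1$ the answer is known. Ameur, Kang and Makarov \cite{AKM} showed that every scaling limit satisfies an integro-differential equation, \emph{Ward's equation}. They identified the limit as the error function field under the hypothesis that it is invariant under translations along the boundary, using a ``$1/8$-formula'' for the dipole moment of the density to fix its position. Convergence to this field was later proved without that hypothesis by Hedenmalm and Wennman \cite{HW} and by Cronvall and Wennman \cite{CW}. These works all rest on the determinantal structure.

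For general $\beta$, the expected form of Ward's equation is
\begin{equation}\label{ward}
\dbar C=R-1-\frac1\beta\,\Lap\log R,
\end{equation}
where $R$ is the limiting density and $C$ is the Cauchy transform of the Berezin kernel. It is derived formally in \cite[Section 7.7]{AKM}, where three points are left open: whether the passage to the limit is legitimate, whether the Berezin kernel has mass one, and whether it is non-negative. Much has since been learned about the bulk \cite{AS,BBNY,BL,L,LS}. On the microscopic scale at the boundary, the results known to us for general $\beta$ are upper bounds for the density and their consequences, such as tightness \cite{A2,T1,T2}. The physics literature describes a much richer picture, with a double layer of universal strength and a density that rises above its bulk value before it falls to zero \cite{CFTW,CSA,DMF,ZW}.

We carry out the programme of \cite{AKM} at every temperature. We prove that all boundary limits are translation invariant, that they satisfy \eqref{ward} and the mass-one equation, and that the $1/8$-formula holds at every regular boundary point with $(2-\beta)/(8\beta)$ in place of $1/8$. From this we obtain the overshoot for $\beta>\pi/2$, and we show that the Berezin kernel of the bulk takes negative values for $\beta\ge2$. We do not prove that the limit is unique. At low temperature, where the gas is believed to freeze, uniqueness should not be expected.

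Two tools replace the correlation kernel. One is a local law that reaches the boundary, obtained from the maximum principle. The other is an argument showing that the gas cannot sustain a shear stress, whatever phase it is in.

\subsection*{Notational conventions}
We write $z=x+iy$, $\L=\{x<0\}$, and $D(a,r)$ for an open disc. We put $\Lap=\d\dbar$ and $dA=dx\,dy/\pi$, so that $\Lap\log|z|^2=\dbar(1/z)=\delta_0$. A function $b$ is identified with the measure $b\,dA$, and $\mu(f)$ means $\int f\,d\mu$. The Cauchy transform is $\calC[g](z)=\int g(w)(z-w)^{-1}dA(w)$.

We fix a smooth, radially decreasing $\theta$ with $\theta=1$ on $D(0,1)$ and compact support in $D(0,2)$. We put $\theta_r(z)=\theta(z/r)$ and $\theta_r^*=\theta_r-\theta_{r/2}$.

For a random variable $X$, we write $\|X\|_q=(\E|X|^q)^{1/q}$, and $X=O_1(\eps)$ means $\E|X|\le C\eps$. Constants $C$ may depend on $\beta$, $Q$, the point at which we rescale, and fixed test functions. They never depend on $n$ or on the length scales.

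\section{Introduction and results}

\subsection{Potential theory and droplets}
Let $Q:\C\to\R\cup\{+\infty\}$ be lower semicontinuous and finite on some open set, with $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|^2>1$. The equilibrium measure $\sigma$ is the probability measure minimizing
$$\iint\log\frac1{|\zeta-\eta|}\,d\sigma(\zeta)\,d\sigma(\eta)+\int Q\,d\sigma .$$
Its support $S$ is the droplet. Our standing assumption is that \emph{$Q$ is $C^2$ in a neighbourhood of $S$}. We use the following standard facts \cite{HM,ST}. One has $d\sigma=\chi_S\,\Lap Q\,dA$, and there is a constant $\gamma$ such that
$$\check Q(\zeta)=\int\log|\zeta-\eta|^2\,d\sigma(\eta)+\gamma$$
satisfies $\check Q=Q$ on $S$ and $\check Q\le Q$ almost everywhere. Nothing is assumed about the topology of $S$.

\subsection{Rescaling $\beta$-ensembles}
Let $p_n\to p$, where $p\in S$ and $\Lap Q(p)>0$, and let $\vartheta_n\in\R$. We rescale by
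\begin{equation}\label{resc}
z=e^{-i\vartheta_n}\sqrt{n\Lap Q(p_n)}\,(\zeta-p_n).
\end{equation}
Let $S_n$ be the image of $S$, let $z_j$ be the images of the particles, and put $\mu_n=\sum\delta_{z_j}$. We denote by $R_{n,k}$ the $k$-point function of $\mu_n$ with respect to $dA$. We assume that $\chi_{S_n}$ converges weakly to the indicator $\chi$ of a set $\Omega$, and we consider two cases.
\begin{itemize}
\item \emph{Boundary case:} $\Omega=\L$. We then put $\xi(z)=2\max(x,0)^2$.
\item \emph{Bulk case:} $\Omega=\C$. We then put $\xi=0$.
\end{itemize}
The boundary case occurs when $S$ is bounded by a $C^1$ arc near $p$, the points $p_n$ lie on that arc, and $e^{i\vartheta_n}$ is the outer normal. For real-analytic potentials with $\Lap Q>0$, this covers all but finitely many boundary points, by Sakai's theorem \cite{Sa}. The bulk case occurs when $\sqrt n\dist(p_n,S^c)\to\infty$.

In all of the theorems, $\beta>0$ is arbitrary unless otherwise stated.

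\subsection{Compactness and translation invariance}

\begin{mth}\label{T1}
Every sequence of integers $n\to\infty$ has a subsequence along which all $R_{n,k}$ converge locally uniformly. The limits $R_k$ are the correlation functions of a unique point field $\mu$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Exterior estimate: $R_k(z_1,\ldots,z_k)\le C^k\exp(-\beta\sum_j\xi(z_j))$.
\item Local law: put $\nu=\mu-\chi$. For all $a\in\C$, $r\ge1$, $q<\infty$ and $f\in C_0^\infty(D(a,r))$,
$$\|\nu(f)\|_q\le C_q\,r^2\log(2r)\sup|\Lap f| .$$
\end{enumerate}
\end{mth}

We call such a $\mu$ a \emph{boundary field} or a \emph{bulk field}, according to the case, and we write $R=R_1$. Tightness and the exterior estimate are essentially due to Thoma \cite{T1,T2}, and equicontinuity of the density was studied in \cite{AT}. The new point is (ii) at the boundary. The microscopic local laws of Armstrong and Serfaty \cite{AS} apply at distances from $\d S$ much larger than $n^{-1/2}$.

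Our central result says that translation invariance need not be assumed.

\begin{mth}\label{T2}
\begin{enumerate}[label=(\roman*)]
\item Every boundary field is invariant in law under the translations $z\mapsto z+it$, $t\in\R$. Every bulk field is invariant under all translations.
\item For $k\ge0$ and fixed $z_1,\ldots,z_k$,
$$R_{k+1}(z_1,\ldots,z_k,w)\to R_k(z_1,\ldots,z_k)$$
when $|w|\to\infty$ and $\dist(w,\Omega^c)\to\infty$. Here $R_0=1$.
\item $R>0$ everywhere.
\end{enumerate}
\end{mth}

Thus a bulk field has $R\equiv1$. A boundary field has a profile $R=R(x)$ that goes from $1$ at $-\infty$ to $0$ at $+\infty$. Translation invariance in the bulk was proved by Lebl\'e \cite{L}. Like his proof, ours belongs to the family of arguments that goes back to Mermin \cite{Me} and to Fr\"ohlich and Pfister \cite{FP}.

\subsection{Ward's equation and the mass-one equation}
Since $R>0$, we can define the Berezin kernel of a limiting field,
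$$B(z,w)=\frac{R(z)R(w)-R_2(z,w)}{R(z)} .$$
There is no reason for $B(z,\cdot)$ to be integrable at low temperature, so we integrate it against smooth cut-offs.

\begin{mth}\label{T3}
Let $\mu$ be a boundary field or a bulk field.
\begin{enumerate}[label=(\roman*)]
\item Ward's equation: the limit
$$C(z)=\lim_{L\to\infty}\int\frac{B(z,w)}{z-w}\,\theta_L(w)\,dA(w)$$
exists locally uniformly, $R$ is $C^1$, and \eqref{ward} holds in the sense of distributions.
\item Mass-one equation: for each $\fii\in C_0^\infty(\C)$ we have, locally uniformly in $z$,
$$\lim_{L\to\infty}\int B(z,w)\,\fii(w/L)\,dA(w)=\fii(0).$$
\end{enumerate}
\end{mth}

Part (ii) is the perfect screening rule: a particle, at the edge or elsewhere, is surrounded by a deficit of exactly one particle. In the physics literature such rules are derived from assumptions on the decay of correlations \cite{Ma}. For bulk fields, (ii) is closely related to the number rigidity proved in \cite{L}.

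\subsection{The dipole formula and the overshoot}
For $\fii\in C_0^\infty(\C)$, let $\fii^\Omega$ be the bounded continuous function that equals $\fii$ on $\Omega$ and is harmonic off the closure of $\Omega$.

\begin{mth}\label{T4}
\begin{enumerate}[label=(\roman*)]
\item For every boundary field,
$$\lim_{L\to\infty}\int_\R(R-\chi)\,\theta_L\,dx=0,\qquad
\lim_{L\to\infty}\int_\R x\,(R-\chi)\,\theta_L\,dx=\frac{2-\beta}{8\beta}.$$
\item For every boundary or bulk field and every real $\fii\in C_0^\infty(\C)$, the variable $\nu(\fii(\cdot/L))$ converges as $L\to\infty$, in law and with its first two moments, to a Gaussian with mean and variance
$$\mathfrak m=\Big(\frac1\beta-\frac12\Big)\int_\Omega\Lap\fii\,dA,\qquad
\mathfrak v=\frac1\beta\int_\C|\d\fii^\Omega|^2\,dA .$$
\end{enumerate}
\end{mth}

The value of the dipole moment was predicted in \cite{CFTW,TF,ZW}. Averaged over a macroscopic piece of the boundary, it is visible in the mean of the central limit theorems of \cite{AHM} (for $\beta=1$) and \cite{LS} (for all $\beta$). Here it is obtained at each boundary point, for each limit. In the bulk, (ii) is a version of the mesoscopic central limit theorem of \cite{BBNY,LS}.

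\begin{mth}\label{T5}
\begin{enumerate}[label=(\roman*)]
\item If $\beta>\pi/2$, every boundary field has $\sup R>1$. Consequently, in the boundary case there are $A,\eps>0$ such that $\max_{|x|\le A}R_{n,1}(x)\ge1+\eps$ for all large $n$.
\item If $\beta\ge2$, the Berezin kernel of every bulk field takes negative values.
\end{enumerate}
\end{mth}

The overshoot in (i) has been seen in simulations \cite{CSA,DMF} and in an expansion to first order in $\beta-1$ \cite{CFTW}. It is expected for all $\beta>1$. Our range contains all Laughlin states.

\subsection{Organization of the paper}
Section \ref{S2} contains the a priori estimates and the proof of Theorem \ref{T1}. In Section \ref{S3} we show that limiting fields satisfy Ward's identity and an energy inequality, neither of which involves $Q$. Theorem \ref{T2} is proved in Section \ref{S4}. In Section \ref{S5} we prove that the shear stress vanishes. Theorems \ref{T3}, \ref{T4} and \ref{T5} are proved in Section \ref{S6}. Section \ref{S7} has some concluding remarks.

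\section{Compactness and a priori estimates}\label{S2}

In this section we prove Theorem \ref{T1}. Throughout, $n$ is large.

\subsection{General notation}
With $z$ and $\zeta$ related by \eqref{resc}, put
$$Q_n(z)=nQ(\zeta),\quad \check Q_n(z)=n\check Q(\zeta),\quad \xi_n=Q_n-\check Q_n,\quad
b_n(z)=\chi_S(\zeta)\frac{\Lap Q(\zeta)}{\Lap Q(p_n)},$$
and $\nu_n=\mu_n-b_n$. Then $0\le b_n\le C$, $\int b_n\,dA=n$, and $b_n\to\chi$ weakly. Up to a constant, $\check Q_n(z)=\int\log|z-w|^2b_n(w)\,dA(w)$. The function $\xi_n$ is non-negative almost everywhere and vanishes on $S_n$. The second derivatives of $Q_n$ are bounded by $C$ within distance $10$ of $S_n$, and also on any fixed disc once $n$ is large.

\begin{lem}\label{xi}
We have $\xi_n\to\xi$ in $C^1_{\rm loc}(\C)$.
\end{lem}

\begin{proof}
On a fixed disc, $\xi_n\ge0$, and $\Lap\xi_n=\Lap Q_n-b_n$ is bounded and tends weakly to $1-\chi=\Lap\xi$. Each point of $\Omega$ is a limit of points of $S_n$, where $\xi_n=0$. By Harnack's inequality and interior estimates, the sequence is precompact in $C^1_{\rm loc}$. A limit differs from $\xi$ by a harmonic function that vanishes on $\Omega$, so it equals $\xi$.
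\end{proof}

\subsection{Upper bounds and equicontinuity}
Given the other particles, $z_j$ has the density
$$\pi_j(z)=\mathrm{const.}\prod_{k\ne j}|z-z_k|^{2\beta}\,e^{-\beta Q_n(z)} .$$
Since $\log\pi_j+C|z|^2$ is subharmonic near $S_n$,
\begin{equation}\label{submean}
\pi_j(a)\le C\int_{D(a,1)}\pi_j\,dA,\qquad a\in S_n .
\end{equation}
The next lemma is a form of Thoma's estimate \cite{T2}. We include a proof because our hypotheses are different.

\begin{lem}\label{dens}
We have $R_{n,k}(z_1,\ldots,z_k)\le C^k\exp(-\beta\sum_j\xi_n(z_j))$.
\end{lem}

\begin{proof}
Condition on the positions of $k-1$ particles. Let $\rho=\sum_j\E\pi_j$ be the one-point function of the remaining ones. By induction it suffices to show that $\rho\le Ce^{-\beta\xi_n}$.

Put $m=\sup_{a\in S_n}\int_{D(a,1)}\rho\,dA\le n$. By \eqref{submean}, $\rho\le Cm$ on $S_n$. The function $\prod_{k\ne j}|z-z_k|^{2\beta}e^{-\beta\check Q_n(z)}$ is continuous, subharmonic off $S_n$, and tends to $0$ at infinity. Off $S_n$ it is therefore bounded by its integral against harmonic measure on $\d S_n$. Taking expectations gives $\rho\le Cm\,e^{-\beta\xi_n}$.

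Fix $a\in S_n$. Let $N$ be the number of remaining particles in $D(a,1)$, and let $N_j$ be the same number with $z_j$ left out. For $z\in D(a,1)$, Jensen's formula on the circles about $z$ of radii between $4$ and $5$ gives
$$4^{\beta N_j}\pi_j(z)\le C\int_{D(a,6)}\pi_j\,dA .$$
Integrate over $z\in D(a,1)$, take expectations and sum over $j$. This yields $\E[N4^{\beta(N-1)}]\le Cm$. The function $t4^{\beta(t-1)}$ is convex for $t\ge0$, so $m4^{\beta(m-1)}\le Cm$. Hence $m\le C$.
\end{proof}

Put $\alpha=\min(1,2\beta)$. For fixed $a\in\C$ and large $n$ we have
\begin{equation}\label{holder}
\|\pi_j\|_{C^\alpha(D(a,1))}\le C\int_{D(a,2)}\pi_j\,dA,
\end{equation}
with $C$ independent of $a$. Indeed, let $h$ be the affine Taylor polynomial of $Q_n$ at $a$. Then $\pi_j=|g|^{2\beta}e^{-\beta(Q_n-h)}$ with $g$ entire, and $Q_n-h$ is bounded in $C^1(D(a,2))$. It remains to apply the sub-mean inequality to $|g|^{2\beta}$ and Cauchy's estimate to $g$.

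By \eqref{holder} and Lemma \ref{dens}, the functions $R_{n,k}$ are locally equicontinuous in each variable. So they converge locally uniformly along a subsequence, which we now fix. The limits $R_k$ are uniformly H\"older continuous and satisfy Theorem \ref{T1}(i). The bound $R_{n,k}\le C^k$ implies that the $R_k$ determine a unique point field $\mu$, and that $\mu_n\to\mu$ in law for the vague topology, with all moments of local counts; see \cite{So}.

We note two further consequences. First, $R_{n,1}e^{\beta Q_n}$ is an integral of logarithmically subharmonic functions, and $Q_n$ equals $|z|^2+o(1)$ up to a harmonic polynomial. Hence
\begin{equation}\label{logsub}
\log R+\beta|z|^2\ \text{ is subharmonic or identically }-\infty .
\end{equation}
Second, for $\fii\in C_0(\C)$ and every disc $D$ of radius $1$,
\begin{equation}\label{palm}
\Big\|\int\big(R_2(\cdot,w)-R(\cdot)R(w)\big)\fii(w)\,dA(w)\Big\|_{C^\alpha(D)}\le C\big(\|\mu(\fii)-\E\mu(\fii)\|_2+\sup|\fii|\big).
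\end{equation}
To see this, put $c=\E\mu(\fii)$. The function on the left is the limit of $\sum_j\E[\pi_j(z)X_j]$, where $X_j=\sum_{k\ne j}\fii(z_k)-c$. By \eqref{holder}, the $C^\alpha$ norm of this sum is at most $C\,\E\sum_{z_j\in2D}|X_j|$, where $2D$ is the concentric disc of radius $2$. Now apply the Cauchy--Schwarz inequality.

\subsection{The local law}
For a disc $D$ of radius $r\ge1$, put
$$\|\nu\|_D=\sup\{|\nu(f)|:\ f\in C_0^\infty(D),\ r^2\sup|\Lap f|\le1\}.$$
By mollification, the supremum may also be taken over continuous $f$ with compact support in $D$ and bounded Laplacian.

\begin{prop}\label{LL}
For each $a\in\overline\Omega$ there is $n_a$ such that, for $n\ge n_a$,
$$\big\|\,\|\nu_n\|_{D(a,r)}\big\|_q\le C_q\log(2r),\qquad r\ge1,\quad q<\infty .$$
The constants $C_q$ do not depend on $a$.
\end{prop}

The proof has two parts. A particle is unlikely to sit where its conditional density is much smaller than elsewhere, so the potential of $\nu_n$ is nearly maximal at every particle. The maximum principle then shows that it is nearly maximal everywhere. The first part uses the Lagrange interpolation identity of Ameur \cite{A1,AR}. The second is related to an argument of Lieb for energy minimizers; see \cite{RS}.

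\begin{proof}
Put $\omega(z)=\log(2+|z-a|^2)$, $K=1+2/\beta$, and
$$V(z)=\int\log|z-w|^2\,d\nu_n(w),\qquad V_j(z)=V(z)-\log|z-z_j|^2 .$$
Then $V\to0$ at infinity, and $\pi_j$ is proportional to $e^{\beta(V_j-\xi_n)}$.

\emph{Step 1: the potential at the particles.} Let
$$\Lambda=\sum_j\frac{e^{-2\omega(z_j)}}{\pi_j(z_j)}\int e^{-2\omega}\pi_j\,dA,\qquad t=\frac1\beta\log(1+\Lambda).$$
In the $j$th term, we first integrate out $z_j$. This gives $\E\Lambda\le\int e^{-2\omega}dA\int e^{-2\omega}R_{n,1}\,dA\le C$. So all moments of $t$ are bounded.

For $w\in S_n$ and every $j$, \eqref{submean} gives $\pi_j(w)\le C\Lambda\,\pi_j(z_j)\,e^{2\omega(w)+2\omega(z_j)}$. We take logarithms and use that $\xi_n(w)=0\le\xi_n(z_j)$ and $\log|w-z_j|^2\le\omega(w)+\omega(z_j)$. With $M=\sup_{S_n}(V-K\omega)$, we obtain
\begin{equation}\label{atpart}
V_j(z_j)\ge M-K\omega(z_j)-t-C\qquad\text{for all }j .
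\end{equation}

\emph{Step 2: the upper bound.} Let $r_0^2=15K$. For $n\ge n_a$, the mass of $b_n$ in $D(a,r_0)$ is at least $7K$. Let $\lambda$ be the multiple of $b_n\chi_{D(a,r_0)}$ that has mass $K$, and put $P(z)=\int\log|z-w|^2d\lambda(w)$. Then
$$7\Lap P\le b_n,\qquad |P-K\omega|\le C .$$
The function $V-P$ is upper semicontinuous, subharmonic off $S_n$, at most $M+C$ on $S_n$, and tends to $-\infty$ at infinity. Hence
$$Y:=M+C+P-V\ge0\quad\text{on }\C .$$

\emph{Step 3: the lower bound.} Since $\Lap V_j\ge-C$, the mean of $V$ over $D(z_j,2)$ is at least $V_j(z_j)-C$. By \eqref{atpart}, the mean of $Y$ over that disc is at most $2K\omega(z_j)+t+C$. Let a bar denote the mean over $D(z,1)$. Because $Y\ge0$, it follows that
\begin{equation}\label{Ybar}
\bar Y(z)-8\bar P(z)\le4t+C
\end{equation}
whenever $z$ is within distance $1$ of a particle. At all other points,
$$\Lap(\bar Y-8\bar P)=\overline{b_n-7\Lap P}\ge0 .$$
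Moreover $\bar Y-8\bar P$ is continuous and tends to $-\infty$ at infinity. So \eqref{Ybar} holds everywhere.

Steps 2 and 3 give $\int_{D(a,r)}|V-M|\,dA\le Cr^2(\log(2r)+t)$. Since $\nu_n(f)=\int(V-M)\Lap f\,dA$, the proposition follows.
\end{proof}

The norm $\|\nu\|_D$ is lower semicontinuous under vague convergence, so the estimate passes to the limit. We claim that it then holds for all centres:
\begin{equation}\label{law}
\big\|\,\|\nu\|_{D(a,r)}\big\|_q\le C_q\log(2r),\qquad a\in\C,\quad r\ge1 .
\end{equation}
If $D(a,2r)$ meets $\Omega$, then $D(a,r)$ lies in a disc of radius $3r$ centred in $\Omega$. If not, then $\|\nu\|_{D(a,r)}\le\mu(D(a,r))$, because $\sup|f|\le r^2\sup|\Lap f|$, and this count has bounded moments by the exterior estimate. The proof of Theorem \ref{T1} is complete.

\section{Ward identities for limiting fields}\label{S3}

\subsection{Linear and quadratic statistics}
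For a kernel $K$ on $\C^2$ we write
$$\qs K=\iint_{z\ne w}K(z,w)\,d\nu(z)\,d\nu(w),$$
and $\qs K_n$ for the same expression with $\nu_n$. If $K$ has compact support, Lemma \ref{dens} gives $\E|\qs K_n|\le C\|K\|_{L^1}$ and
\begin{equation}\label{triv}
\E|\qs K|\le C\iint|K(z,w)|\,e^{-\beta\xi(z)-\beta\xi(w)}\,dA(z)\,dA(w).
\end{equation}

Call a locally bounded function $f$ \emph{tame}, with constants $r_0,m$, if it is harmonic and bounded by $m/|z|$ for $|z|>r_0$. Call a locally integrable kernel $K$ tame if it vanishes when $|z|,|w|>r_0$, and if for $|z|\le r_0$ the functions $K(z,\cdot)$ and $K(\cdot,z)$ are harmonic and bounded by $m/|w|$ in $|w|>2r_0$.

For tame $f$ and $r\ge8r_0$ we have $r^2|\Lap(f\theta_r^*)|\le Cm/r$, so $|\nu(f\theta_r^*)|\le Cm\|\nu\|_{D(0,2r)}/r$. For a tame kernel we apply this bound in one variable and integrate against $|\nu|$ over $D(0,r_0)$ in the other. By the local law, the limits
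$$\nu(f)=\lim_{L\to\infty}\nu(f\theta_L),\qquad \qs K=\lim_{L\to\infty}\qs{K\cdot\theta_L\otimes\theta_L}$$
exist in $L^1$, with remainders
\begin{equation}\label{tail}
O_1\big(C(r_0)\,mL^{-1}\log L\big),\qquad L\ge8r_0 .
\end{equation}
The same bound holds for $\nu_n$, uniformly in $n$. It also shows that the cut-off $\theta_L(z-w)$, or a cut-off with another centre, gives the same value of $\qs K$.

\begin{lem}\label{conv}
Let $K$ be tame, and let $f_n$ be tame with common constants and converge locally uniformly to $f$. Then $(\mu_n,\nu_n(f_n),\qs K_n)$ converges in law to $(\mu,\nu(f),\qs K)$, and $\nu_n(f_n)$ and $\qs K_n$ are uniformly integrable.
\end{lem}

\begin{proof}
By \eqref{tail} and Lemma \ref{dens}, we can replace $f_n$ and $K$ by fixed continuous functions of compact support, with errors that are small in $L^1$ uniformly in large $n$. The statistics are then continuous functions of $(\mu_n,b_n)$ with bounded second moments.
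\end{proof}

For $\psi\in C_0^\infty(\C)$, the kernel
$$K_\psi(z,w)=\frac{\psi(z)-\psi(w)}{z-w}$$
is tame. We say that $\psi$ has \emph{scale $L$} if it is supported in a disc of radius $2L$ and $|\nabla^i\psi|\le L^{-1-i}$ for $0\le i\le5$.

\begin{lem}\label{quad}
\begin{enumerate}[label=(\roman*)]
\item Let $K$ be smooth and supported in a product of discs of radii $r,r'\ge1$. Suppose that $|\nabla_z^i\nabla_w^jK|\le m\,r^{-i}(r')^{-j}$ for $i,j\le2$. Then
$$\qs K=-\int K(z,z)\,d\mu(z)+O_1\big(m\log(2r)\log(2r')\big).$$
\item Let $E$ be a union of $N$ discs of radius $s\ge1$. Put $v=\Phi(z)-w$, where $\Phi$ is affine and distorts distances by a factor at most $2$. Suppose that $K$ vanishes unless $z\in E$ and $|v|\le20s$, that $|K|\le m/|v|$ for $|v|\le1$, and that $|\nabla^iK|\le m|v|^{-i}$ for $|v|\ge1$ and $i\le4$. Then $\qs K=O_1(mNs^2)$. If $\Phi$ is the identity and $r\ge1$, then $\qs{(1-\theta_r(v))K}=O_1(mNs^2/r)$.
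\item If $\psi$ has scale $L\ge1$ and $1\le r\le L$, then
$$\qs{K_\psi}=O_1(1),\qquad \qs{L^2K_\psi^2}=O_1(1),\qquad \qs{(1-\theta_r(z-w))K_\psi}=O_1(1/r).$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $D,D'$ be the discs. Applying the definition of the norm in each variable gives $|\iint K\,d\nu\,d\nu|\le Cm\|\nu\|_D\|\nu\|_{D'}$. Now use \eqref{law}.

(ii) Write $K=\theta(v)K+\sum_\rho\theta_\rho^*(v)K$, with $\rho=2,4,\ldots$. The first term is covered by \eqref{triv}. A partition of unity in $z$ splits the term of index $\rho$ into $O(Ns^2/\rho^2)$ kernels as in (i), with radii of order $\rho$. Apart from the diagonal terms, they contribute $O_1(mNs^2\rho^{-2}\log^2(2\rho))$, which is $O_1(mNs^2/\rho)$. The diagonal terms add up to $O_1(mNs^2)$, and they vanish if $\Phi$ is the identity. For the last assertion, sum over $\rho=2r,4r,\ldots$.

(iii) After multiplication by $\theta_{8L}(z-w)$, the kernels $K_\psi$ and $L^2K_\psi^2$ satisfy (ii) with $s=L$, $N=O(1)$ and $m=O(L^{-2})$. Where $|z-w|$ is of order $\rho\ge8L$, only one of the variables can lie in $\supp\psi$. There (i) applies, with radii of order $L$ and $\rho$, and with $m=O(1/(L\rho))$. The sum over dyadic $\rho$ is $O_1(1/L)$.
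\end{proof}

\subsection{Ward's identity}
For $\psi\in C_0^\infty(\C)$, put
$$f_\psi=\calC[\psi\chi]+\psi\,\d\xi,\qquad W[\psi]=\mu(\d\psi)+\frac\beta2\qs{K_\psi}-\beta\,\nu(f_\psi).$$

\begin{prop}\label{wardid}
Let $f\in C_0^\infty(\C)$ be real, and let $\Gamma\in C^1(\R)$ be bounded with bounded derivative. Then
$$\E\big[\Gamma(\mu(f))\,W[\psi]\big]=-\E\big[\Gamma'(\mu(f))\,\mu(\psi\,\d f)\big].$$
\end{prop}

\begin{proof}
For finite $n$, integration by parts in each variable gives the same identity with $\mu_n$ in place of $\mu$, and with $W[\psi]$ replaced by
$$\mu_n(\d\psi)+\frac\beta2\sum_{j\ne k}K_\psi(z_j,z_k)-\beta\mu_n(\psi\,\d Q_n).$$
Insert $\mu_n=\nu_n+b_n$ in the double sum. We have
$$\int K_\psi(\cdot,w)\,b_n(w)\,dA(w)=\psi\,\d\check Q_n-\calC[\psi b_n],\qquad b_n(\psi\,\d\check Q_n)=-b_n(\calC[\psi b_n]),$$
and $\d\xi_n=0$ on $S_n$. So the expression above equals
$$\mu_n(\d\psi)+\frac\beta2\qs{K_\psi}_n-\beta\,\nu_n\big(\calC[\psi b_n]+\psi\,\d\xi_n\big).$$
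Lemmas \ref{xi} and \ref{conv} allow us to pass to the limit.
\end{proof}

\subsection{An energy inequality}
A \emph{move} is a measurable family $(\Phi_s)_{0\le s\le1}$ of area-preserving bijections of $\C$ that preserve $\Omega$ and are the identity outside a common disc. One should think of each particle as drawing its own uniform $s$. Put $Tf=\int_0^1f\circ\Phi_s\,ds$ and
$$k(z,w)=\log|z-w|-\int_0^1\!\!\int_0^1\log|\Phi_s(z)-\Phi_{s'}(w)|\,ds\,ds' .$$
The kernel $k$ is tame. The \emph{cost} of the move is $\calE=\qs k+\mu(T\xi-\xi)$.

\begin{prop}\label{move}
For every move, $\E e^{-\beta\calE}\le1$. If $\Phi_s=\Phi$ is a homeomorphism independent of $s$, and $g$ is a bounded continuous function of the configuration, then
$$\E\exp\big(g(\Phi_*\mu)-\beta\calE\big)\le\E\exp g(\mu).$$
\end{prop}

\begin{proof}
The map $(z_j)\mapsto(\Phi_{s_j}(z_j))$ preserves volume for every choice of $(s_j)$. By a change of variables, and Jensen's inequality in the $s_j$, both assertions hold for finite $n$ with $\calE$ replaced by the mean change of energy
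$$\calE_n=\sum_{j\ne l}k(z_j,z_l)+\mu_n(TQ_n-Q_n).$$
Put $e_n(z)=\int\log|z-w|^2(T^*b_n-b_n)(w)\,dA(w)$, where $T^*$ is the adjoint of $T$. Then $2\int k(\cdot,w)b_n(w)\,dA(w)=\check Q_n-T(\check Q_n+e_n)$ and $b_n(T\check Q_n-\check Q_n)=b_n(e_n)$. Inserting $\mu_n=\nu_n+b_n$ in the double sum, we find
$$\calE_n=\qs k_n+\mu_n(T\xi_n-\xi_n)-\nu_n(Te_n)+\tfrac12b_n(e_n-Te_n).$$
The densities $T^*b_n-b_n$ are bounded, supported in a fixed disc, have total mass zero, and tend weakly to $T^*\chi-\chi=0$. So the functions $e_n$ and $Te_n$ are tame with common constants and tend to zero locally uniformly. By Lemmas \ref{xi} and \ref{conv}, $(\mu_n,\calE_n)\to(\mu,\calE)$ in law. Fatou's lemma finishes the proof.
\end{proof}

\section{Translation invariance}\label{S4}

In this section we prove Theorem \ref{T2}. The plan is to translate the particles near a given point by a flow whose cost is as small as we please.

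\subsection{The cost of a flow}
We identify vector fields with complex functions. Call a field $u\in C_0^\infty(\C)$ \emph{admissible} if it is divergence free and tangent to $\d\Omega$. For any $u\in C_0^\infty(\C)$, put $u'=(u\cdot\nabla)u$ and
$$A(u)=-\re\qs{K_u}+\mu(u\cdot\nabla\xi),\qquad
\calB(u)=A(u')+\re\qs{K_u^2}+4\mu\big((1-\chi)(\re u)^2\big).$$

\begin{lem}\label{bog}
Let $u$ be admissible. Then $\E A(u)=0$. Further, let $F=Y\,\Gamma(\mu(f))$, where $f\in C_0^\infty(\C)$, $\Gamma$ is bounded with two bounded derivatives, and $Y$ is a bounded continuous function of the configuration outside $\supp u$, all real. Then
$$\Big(\E\big[Y\,\Gamma'(\mu(f))\,\mu(u\cdot\nabla f)\big]\Big)^2\le\beta\,\E\calB(u)\cdot\Var F .$$
\end{lem}

\begin{proof}
The flow $\Phi_t=\mathrm{id}+tu+\frac12t^2u'+O(t^3)$ of $u$ is a move. Its kernel is
$$-\re\log\frac{\Phi_t(z)-\Phi_t(w)}{z-w}=-t\re K_u+\frac{t^2}2\re\big(K_u^2-K_{u'}\big)+O(t^3).$$
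The remainder is uniformly $O(t^3)$, and is tame with $m=O(t^3)$. The flow preserves $\Omega$, and $\xi=2x^2$ off $\Omega$. By \eqref{triv} and \eqref{tail}, the cost is therefore
$$\calE_t=tA(u)+\tfrac12t^2\calB(u)+O_1(|t|^3),$$
with a constant depending on $u$. Proposition \ref{move} and Jensen's inequality give $\E\calE_t\ge0$ for both signs of $t$. Hence $\E A(u)=0$.

Next take $g=\lambda tF$ in Proposition \ref{move}, with $\lambda\in\R$. By Jensen's inequality,
$$\lambda t\,\E F\big((\Phi_t)_*\mu\big)-\beta\,\E\calE_t\le\log\E e^{\lambda tF}.$$
Let $d$ be the expectation in the statement of the lemma. Comparing the terms of order $t^2$, we get $2\lambda d\le\beta\,\E\calB(u)+\lambda^2\Var F$. Since $\lambda$ is arbitrary, the lemma follows.
\end{proof}

\subsection{A cheap translation}
Let $e$ be a unit vector, $a\in\C$, $r_0\ge1$ and $J\ge1$. The field
$$u_0(z)=2i\,\dbar\big(\im(\bar ze)\,\theta(z)\big)$$
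is divergence free, equals $e$ on $D(0,1)$, and is tangent to the line $\R e$. Put
$$\ell_j=4^jr_0,\qquad u_j(z)=u_0\Big(\frac{z-a}{\ell_j}\Big),\qquad u=\frac1J\sum_{j=1}^Ju_j .$$
Then $u=e$ on $D(a,r_0)$. We consider two situations:
\begin{enumerate}[label=(\alph*)]
\item $\Omega=\L$, $a=0$ and $e=i$;
\item $D(a,2\ell_J)\subset\Omega$, and $e$ is arbitrary.
\end{enumerate}
In both of them the fields $u_j$, their derivatives $\d_eu_j$ in the direction $e$, and $u$ are admissible.

\begin{lem}\label{cheap}
In both situations, $\E\calB(u)\le C/J$.
\end{lem}

\begin{proof}
We treat the three terms of $\calB(u)$ in turn.

On the annulus $\ell_j\le|z-a|\le2\ell_j$, which carries $\nabla u_j$, we have $u_l=0$ for $l<j$ and $u_l=e$ for $l>j$. Hence
$$u'=\frac1{J^2}\sum_j\big(u_j'+(J-j)\,\d_eu_j\big).$$
By Lemma \ref{bog}, $\E A(\d_eu_j)=0$. The field $u_j'$ is a bounded multiple of a function of scale $\ell_j$. So $\qs{K_{u_j'}}=O_1(1)$ by Lemma \ref{quad}(iii), and $\mu(u_j'\cdot\nabla\xi)=O_1(1)$ by the exterior estimate. Thus $|\E A(u')|\le C/J$.

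Next, $K_u^2=J^{-2}\sum_{l,j}K_{u_l}K_{u_j}$. Each term with $l=j$ gives $O_1(1)$, by Lemma \ref{quad}(iii) applied to $u_j/\ell_j$. For $l<j$,
$$K_{u_l}K_{u_j}=\frac{u_l(z)\,(e-u_j(w))}{(z-w)^2}+\frac{u_l(w)\,(e-u_j(z))}{(z-w)^2}.$$
In the first summand, $|z-a|\le2\ell_l$ and $|w-a|\ge\ell_j\ge4\ell_l$. We apply Lemma \ref{quad}(i) on the dyadic annuli where $|w-a|$ is of order $\rho\ge\ell_j$, with $m=O(\rho^{-2})$. This gives $\qs{K_{u_l}K_{u_j}}=O_1(1/\ell_j)$. Since $\sum_jj/\ell_j\le C$, we get $\qs{K_u^2}=O_1(1/J)$.

The third term vanishes in situation (b). In situation (a), the functions $\re u_j$ have disjoint supports, and $|\re u_j|\le C|x|/\ell_j$. By the exterior estimate, this term has expectation at most $CJ^{-2}\sum_j\ell_j^{-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
Let $f$ be supported in $D(a,r_0)$. The two lemmas give
\begin{equation}\label{MW}
\Big(\E\big[Y\,\Gamma'(\mu(f))\,\mu(\d_ef)\big]\Big)^2\le\frac CJ\,\Var\big(Y\,\Gamma(\mu(f))\big).
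\end{equation}

(i) In the boundary case use situation (a). In the bulk case use (b), with $a=0$. In both cases $r_0$ is arbitrary and we may let $J\to\infty$. Taking $Y=1$ and $\Gamma=\cos,\sin$, we see that $\E\exp(i\mu(f(\cdot+te)))$ has derivative zero in $t$, for every real test function $f$. So the law of $\mu$ is invariant under translations in the direction $e$.

(ii) Let $h\in C_0(\C^k)$ be real, and let $Y$ be the sum of $h$ over all $k$-tuples of distinct particles. (If $k=0$, take $Y=1$.) By truncation and dominated convergence, \eqref{MW} holds for this $Y$ and for $\Gamma(t)=t$, provided that $Y$ depends only on the particles outside $D(a,2\ell_J)$. Put
$$\rho_a(w)=\int h(z_1,\ldots,z_k)\,R_{k+1}(z_1,\ldots,z_k,a+w)\prod_jdA(z_j).$$
These functions are bounded and equicontinuous. For a test function $f$ and large $|a|$ we have $\E[Y\mu(f(\cdot-a))]=\int f\rho_a\,dA$.

Let $|a|\to\infty$ and $\dist(a,\Omega^c)\to\infty$. In situation (b) we can then let $J\to\infty$, and \eqref{MW} shows that $\int\rho_a\,\d_ef\,dA\to0$ for all $f$ and $e$. So every limit point of $(\rho_a)$ is a constant $c$. The local law gives $|\E[Y\nu(\theta_r(\cdot-a))]|\le C\log(2r)$. Hence $|c-\E Y|\,r^2\le C\log(2r)$ for all $r\ge1$, and so $c=\E Y$. As $h$ is arbitrary and $R_{k+1}$ is uniformly continuous, (ii) follows.

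(iii) By (ii), $R$ is not identically zero. By \eqref{logsub}, its zero set is then polar. By (i) this set is a union of lines, so it is empty. \qed

\section{Vanishing of the shear stress}\label{S5}

In this section we evaluate the quadratic term in Ward's identity on large scales. Put $\kappa=1/100$.

\begin{prop}\label{stress}
If $\psi$ has scale $L\ge1$, then $\qs{K_\psi}=-\int_\Omega\d\psi\,dA+O_1(L^{-\kappa})$.
\end{prop}

Near the diagonal, $K_\psi$ is close to $\d\psi+\dbar\psi\cdot\bar v/v$, where $v=z-w$. The second summand measures the shear stress of the configuration, and by Lemma \ref{quad} its contribution could be as large as the main term. In \cite{BBNY,LS} the corresponding term is controlled with the help of expansions of the free energy. We argue directly. If there were a shear stress, we could lower the energy in proportion to the area by letting the particles inside an ellipse slide along the concentric ellipses. The slip along the outer ellipse would cost much less.

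\subsection{Sliding along ellipses}
Fix $\tau\in\C$ with $|\tau|=1$, and put
$$s_\tau(v)=\re(\tau\bar v/v),\qquad Mv=2iv+\tau\bar v,\qquad |v|_\tau^2=\im(\bar v\,Mv)=2|v|^2+\im(\tau\bar v^2).$$
Then $|v|\le|v|_\tau\le\sqrt3\,|v|$. The real-linear map $M$ has trace zero. So $e^{\eps M}$ preserves area, and since it commutes with $M$, it also preserves $|\cdot|_\tau$.

Let $\ell$ be large and put $\delta=\ell^{3/4}$. Fix a smooth increasing function $h$ with $h=0$ on $(-\infty,0]$ and $h=1$ on $[1,\infty)$, and define
$$\eta(z)=\eta_a(z)=h\Big(\frac{\ell-|z-a|_\tau}\delta\Big).$$
This function vanishes outside $D(a,\ell)$, and $|\nabla^i\eta|\le C_i\delta^{-i}$.

If $s$ is smooth away from $0$ and homogeneous of degree $0$, and $1\le r\le\delta/2$, then
\begin{equation}\label{hom}
\begin{aligned}
\qs{\eta(z)\eta(w)\,s(z-w)}&=O_1(\ell^2),\\
\qs{\eta(z)\eta(w)\,(1-\theta_r(z-w))\,s(z-w)}&=O_1(\ell^2/r+\ell\log^2\ell).
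\end{aligned}
\end{equation}
Indeed, Lemma \ref{quad}(ii) applies to these kernels multiplied by $\theta_\delta(z-w)$. What remains vanishes on the diagonal and is covered by Lemma \ref{quad}(i), with radii of order $\ell$ and $m=O((\ell/\delta)^4)=O(\ell)$.

\begin{lem}\label{slip}
If $D(a,\ell)\subset\Omega$, then $X:=\qs{\eta(z)\eta(w)\,s_\tau(z-w)}=O_1(\ell^{19/10})$.
\end{lem}

\begin{proof}
Let $|\eps|\le1$ and $\Phi(z)=a+e^{\eps M}(z-a)$. Put $\Phi_s(z)=\Phi(z)$ if $\eta(z)>s$, and $\Phi_s(z)=z$ otherwise. Since $\eta\circ\Phi=\eta$, this is a move. It satisfies $T\xi=\xi$, and its kernel is
$$k(z,w)=\eta(z)\eta(w)\,k_0(z-w)+k_1(z,w)+k_1(w,z),$$
where
$$k_0(v)=\log\frac{|v|}{|e^{\eps M}v|},\qquad k_1(z,w)=\eta(z)\,(1-\eta(w))\log\frac{|z-w|}{|\Phi(z)-w|}.$$
We have $k_0=-\eps s_\tau+\eps^2s$, where $s$ is homogeneous of degree $0$, with derivatives on the unit circle bounded uniformly in $\eps$. By \eqref{hom}, the first term of $k$ contributes $-\eps X+O_1(\eps^2\ell^2)$.

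To estimate $\qs{k_1}$, write $\log|v|=\theta_\delta(v)\log(|v|/\delta)+g(v)$. The function $g$ is smooth, and $|\nabla^ig|\le C_i\delta^{-i}$ for $i\ge1$. The singular part gives the two kernels
$$\eta(z)\,(1-\eta(w))\,\theta_\delta(v)\log(|v|/\delta),\qquad v=z-w\quad\text{or}\quad v=\Phi(z)-w .$$
Since $\Phi$ preserves $|z-a|_\tau$, both vanish unless $z$ is within distance $C\delta$ of the curve $|z-a|_\tau=\ell$. By Lemma \ref{quad}(ii), with $N=O(\ell/\delta)$ discs of radius $\delta$ and $m=O(\log\ell)$, they contribute $O_1(\ell\delta\log\ell)$.

The smooth part is $\eta(z)(1-\eta(w))\big(g(z-w)-g(\Phi(z)-w)\big)$. After multiplication by $\theta_{4\ell}(w-a)$, it satisfies Lemma \ref{quad}(i) with radii of order $\ell$ and $m=O((\ell/\delta)^4\log\ell)$. On the diagonal it is $O(\log\ell)$ and is supported in a set of area $O(\ell\delta)$. Where $|w-a|$ is of order $\rho\ge4\ell$, it satisfies Lemma \ref{quad}(i) with radii of order $\ell$ and $\rho$, and with $m=O((\ell/\delta)^2\ell/\rho)$. Altogether,
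$$\qs{k_1}=O_1(\ell^{7/4}\log\ell+\ell\log^3\ell)=O_1(\ell^{9/5}).$$

So the cost of the move is $\calE=-\eps X+O_1(\eps^2\ell^2+\ell^{9/5})$. By Proposition \ref{move}, the negative part of $\calE$ has expectation at most $1/\beta$. Taking $\eps=\ell^{-1/10}$ and $\eps=-\ell^{-1/10}$, we bound the positive and the negative part of $X$.
\end{proof}

\subsection{Proof of Proposition \ref{stress}}
By Lemma \ref{quad}(iii) we may assume that $L$ is large. Put $\ell=L^{1/2}$ and $r=L^\kappa$. For a weight $g$, and for $s=1$ or $s=s_\tau$, write
$$N_s[g]=\qs{g(z)\,\theta_r(z-w)\,s(z-w)} .$$
By \eqref{triv},
\begin{equation}\label{Ntriv}
\E|N_s[g]|\le Cr^2\int|g|\,e^{-\beta\xi}\,dA .
\end{equation}
By Lemma \ref{quad}(iii), the factor $\theta_r(z-w)$ can be inserted in $\qs{K_\psi}$ with an error $O_1(1/r)$. On its support, $K_\psi=\d\psi(z)+\dbar\psi(z)\,\bar v/v+O(rL^{-3})$, and $\bar v/v=s_1(v)+is_{-i}(v)$. By \eqref{triv} the Taylor remainder contributes $O_1(r^3/L)$. Thus
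$$\qs{K_\psi}=N_1[\d\psi]+N_{s_1}[\dbar\psi]+iN_{s_{-i}}[\dbar\psi]+O_1(1/r).$$

A partition of unity splits the kernel of $N_1[\d\psi]$ into $O(L^2/r^2)$ pieces as in Lemma \ref{quad}(i), with radii of order $r$ and $m=O(L^{-2})$. So $N_1[\d\psi]=-\mu(\d\psi)+O_1(1/r)$. By the local law, $\mu(\d\psi)=\int_\Omega\d\psi\,dA+O_1(1/L)$.

It remains to show that $N_s[g]=O_1(1/r)$ for $s=s_\tau$ and $g=\dbar\psi$. Let $\Omega'$ be the set of points $a$ with $D(a,\ell)\subset\Omega$. For $a\in\Omega'$ we use Lemma \ref{slip}, the second line of \eqref{hom}, and the bound $|\eta_a(z)-\eta_a(w)|\le Cr/\delta$ for $|z-w|\le2r$. They give
$$N_s[\eta_a^2]=O_1\big(\ell^{19/10}+\ell^2/r+\ell\log^2\ell+\ell^2r^3/\delta\big)=O_1(\ell^2/r).$$
Let $c=\int\eta_0^2\,dA$, which is of order $\ell^2$, and put
$$\tilde g(z)=\frac1c\int_{\Omega'}g(a)\,\eta_a(z)^2\,dA(a).$$
Since $\int|g|\,dA\le C$, we get $N_s[\tilde g]=O_1(1/r)$. The difference $g-\tilde g$ is supported in a disc of radius $3L$. It is $O(\ell L^{-3})$ at distance at least $2\ell$ from $\Omega^c$, and $O(L^{-2})$ elsewhere. So $\int|g-\tilde g|e^{-\beta\xi}dA\le C\ell/L$. By \eqref{Ntriv}, $N_s[g-\tilde g]=O_1(r^2\ell/L)=O_1(1/r)$. \qed

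\section{Ward's equation and the sum rules}\label{S6}

In this section we prove Theorems \ref{T3}, \ref{T4} and \ref{T5}.

\subsection{Ward's equation}
Put
$$C_L(z)=\int\frac{B(z,w)}{z-w}\,\theta_L(w)\,dA(w),\qquad U_L=\calC[(R-\chi)\theta_L].$$
Both are continuous. Let $z$ lie in a compact set, let $r$ be large, and take $\fii(w)=\theta_r^*(w)/(z-w)$. The local law gives $\|\nu(\fii)\|_2\le C\log r/r$. By this and \eqref{palm}, both $|U_r-U_{r/2}|$ and $R\,|C_r-C_{r/2}|$ are at most $C\log r/r$ at $z$. The same bound holds for the difference between two cut-offs with radii in $[r/2,r]$. Hence $C_L\to C$ and $U_L\to U$ locally uniformly, and $\dbar U=R-\chi$.

If $\theta_L=1$ on $\supp\psi$, then
$$\tfrac12\qs{K_\psi\cdot\theta_L\otimes\theta_L}-\nu\big(\theta_L\,\calC[\psi\chi]\big)=\iint_{z\ne w}\frac{\psi(z)\theta_L(w)}{z-w}\,d\mu(z)\,d\nu(w).$$
The right-hand side has expectation $\int\psi R\,(U_L-C_L)\,dA$. So the identity $\E W[\psi]=0$ of Proposition \ref{wardid} says that
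$$\d R=\beta R\,(U-C-\d\xi)$$
in the sense of distributions. The right-hand side is continuous and $R$ is real, so $R$ is $C^1$. Dividing by $\beta R$ and applying $\dbar$, with $\Lap\xi=1-\chi$, we obtain \eqref{ward}. This proves Theorem \ref{T3}(i).

\subsection{Linear statistics on large scales}
Fix a real $\fii\in C_0^\infty(\C)$, and put $\fii_L=\fii(\cdot/L)$ and $X_L=\nu(\fii_L)$. By the local law, $\|X_L\|_q\le C_q\log(2L)$. Following \cite{AHM}, we use the harmonic extension of $\fii$ to choose $\psi$ so that $\re f_\psi$ is close to $\fii$.

In the bulk case put $G=\fii$. In the boundary case let
$$g(z)=\frac1\pi\int_\R\frac{\fii(it)}{z-it}\,dt .$$
In the right half-plane, $g$ is holomorphic and smooth up to the boundary, and $\re g=\fii^\Omega$. It is also holomorphic near infinity, where it vanishes. Choose a smooth function $G$ on $\C$ such that $\re G=\fii$ everywhere, and $\im G=\im g$ both for $x>0$ and near infinity.

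In both cases put $\psi=\dbar G$ and $\psi_L(z)=L^{-1}\psi(z/L)$. Then $|\nabla^j\psi|\le C_j(1+|z|)^{-2-j}$.

\begin{lem}\label{master}
For $f$ and a real $\Gamma$ as in Proposition \ref{wardid}, and for $L\ge1$,
$$\E\big[\Gamma(\mu(f))\,(X_L-\mathfrak m)\big]=\frac1\beta\,\E\big[\Gamma'(\mu(f))\re\mu(\psi_L\,\d f)\big]+O\big(L^{-\kappa}\sup|\Gamma|\big).$$
The implied constant does not depend on $f$ or $\Gamma$.
\end{lem}

\begin{proof}
Let $\phi$ be a function of scale $s\ge1$ supported in $D(0,2s)$. By Proposition \ref{stress} and the local law,
\begin{equation}\label{Wphi}
W[\phi]=\Big(1-\frac\beta2\Big)\int_\Omega\d\phi\,dA-\beta\,\nu(f_\phi)+O_1(s^{-\kappa}).
\end{equation}
Decompose $\psi_L=\sum_{k\ge0}\phi_k$, where $\phi_0=\psi_L\theta_L$ and $\phi_k=\psi_L\theta^*_{2^kL}$ for $k\ge1$. Each $\phi_k$ is $O(2^{-k})$ times a function of scale $2^kL$. We apply Proposition \ref{wardid} and \eqref{Wphi} to each $\phi_k$, and sum. The errors add up to $O(L^{-\kappa}\sup|\Gamma|)$, and $\re\int_\Omega\d\psi_L\,dA=\int_\Omega\Lap\fii\,dA$. So the lemma follows once we show that
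\begin{equation}\label{goal}
\re\sum_k\nu(f_{\phi_k})=X_L+O_1(1/L).
\end{equation}

For $\phi$ as above, $f_\phi$ is $C^1$ with bounded Laplacian, since the singular parts of $\d(\phi\chi)$ and $\Lap(\phi\,\d\xi)$ cancel. By scaling, $|f_\phi|+s|\nabla f_\phi|+s^2|\Lap f_\phi|\le C$, and $f_\phi$ is holomorphic and $O(s/|z|)$ for $|z|>2s$. The local law gives
$$\E|\nu(f_\phi\theta)|+\sum_{r=2,4,\ldots}\E|\nu(f_\phi\theta_r^*)|\le C\log^2(2s).$$
We may therefore interchange the sum over $k$ with the sum over $r$. The left-hand side of \eqref{goal} is then $\re\nu(f_{\psi_L})$, defined by means of cut-offs, and $f_{\psi_L}(z)=f_\psi(z/L)$.

In the bulk case $f_\psi=\fii$, and we are done. In the boundary case, consider the function equal to $G$ on $\L$ and to $g$ on the right half-plane. It is continuous, vanishes at infinity, and has $\dbar$-derivative $\psi\chi$. So it equals $\calC[\psi\chi]$, and $f_\psi=G$ on $\L$. For $x>0$, put $d=G-g$. This function vanishes on the imaginary axis, and $\psi=\dbar d$. By Taylor's formula,
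$$f_\psi-G=-d+2x\,\dbar d=O\big(x^2(1+|y|)^{-3}\big),\qquad x>0 .$$
Thus $\re f_{\psi_L}-\fii_L$ vanishes on $\L$, and it is $O(x^2L^{-2}(1+|y|/L)^{-3})$ elsewhere. The exterior estimate now gives \eqref{goal}.
\end{proof}

\subsection{The dipole formula and the Gaussian limit}
We prove Theorem \ref{T4}. With $\Gamma=1$, Lemma \ref{master} gives
\begin{equation}\label{mean}
\E X_L=\mathfrak m+O(L^{-\kappa}).
\end{equation}
In the boundary case, take $\fii(z)=\fii_1(x)\fii_2(y)$ with $\int\fii_2\,dy=\pi$. Then $\int_\L\Lap\fii\,dA=\fii_1'(0)/4$. By Theorem \ref{T2}, $R$ depends only on $x$, so \eqref{mean} becomes
$$L\int_\R\fii_1(x/L)\,(R-\chi)\,dx\longrightarrow\frac{2-\beta}{8\beta}\,\fii_1'(0).$$
The choices $\fii_1=\theta$ and $\fii_1=x\theta$ prove part (i).

For part (ii), take $f=\fii_L$ in Lemma \ref{master}. By the local law, $\mu(\psi_L\,\d\fii_L)=\int_\Omega\psi\,\d\fii\,dA+O_1(1/L)$. Moreover,
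$$\re\int_\Omega\psi\,\d\fii\,dA=\int_\Omega|\d\fii|^2\,dA-\frac1{4\pi}\int_\Omega d\fii\wedge d(\im G)=\beta\mathfrak v .$$
In the boundary case, the last equality holds because Stokes' theorem gives
$$\int_\L d\fii\wedge d(\im G)=-\int_{x>0}d(\re g)\wedge d(\im g)=-\int_{x>0}|\nabla\re g|^2\,dx\,dy .$$
After a shift of the argument of $\Gamma$, we obtain
$$\E\big[\Gamma(X_L)(X_L-\mathfrak m)\big]=\mathfrak v\,\E\Gamma'(X_L)+O\big(L^{-\kappa}(\sup|\Gamma|+\sup|\Gamma'|)\big).$$
With trigonometric $\Gamma$, this shows that the characteristic function $\Psi$ of $X_L-\mathfrak m$ satisfies $\Psi'(t)=-\mathfrak vt\,\Psi(t)+o(1)$, locally uniformly in $t$. This gives the Gaussian limit. Finally let $\Gamma$ be a smooth truncation of $t-\mathfrak m$ at height $L^{\kappa/2}$. Since $\|X_L\|_q\le C_q\log(2L)$ for all $q$, the truncation is negligible, and $\E(X_L-\mathfrak m)^2\to\mathfrak v$. \qed

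\subsection{The mass-one equation}
We prove Theorem \ref{T3}(ii), for which we may assume that $\fii$ is real. Let $f$ be supported in a fixed disc, with $\|f\|_{C^1}\le1$. Apply Lemma \ref{master}, with $\Gamma$ a smooth truncation of the identity at height $L^{\kappa/2}$. The term containing $\psi_L$ is $O(1/L)$, and $\|\mu(f)-\Gamma(\mu(f))\|_2\le CL^{-\kappa/2}$. Together with \eqref{mean}, this gives
$$\Cov\big(\mu(f),\mu(\fii_L)\big)=O(L^{-\kappa/3}).$$
This covariance equals $\int fh_L\,dA$, where
$$h_L(z)=R(z)\Big(\fii_L(z)-\int B(z,w)\,\fii_L(w)\,dA(w)\Big).$$
By \eqref{palm}, the $C^\alpha$ norm of $h_L$ on a fixed disc is $O(\log L)$. Testing against a mollifier of radius $s\le1$, we find that
$$|h_L|\le C\big(s^\alpha\log L+s^{-3}L^{-\kappa/3}\big)$$
on compact sets. With $s=L^{-\kappa/10}$, the right-hand side tends to zero. Since $R$ is continuous and positive, the proof is complete. \qed

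\subsection{The overshoot}
We prove Theorem \ref{T5}.

(i) Suppose that a boundary field has $R\le1$. Then $R-\chi$ has constant sign on each half-line. By monotone convergence and the exterior estimate, the integrals in Theorem \ref{T4}(i) converge absolutely, and the cut-offs can be dropped.

The function $f=-\log R$ is non-negative, and $f''\le4\beta$ by \eqref{logsub}. So $0\le f(x)+f'(x)t+2\beta t^2$ for all $t$, which gives $(f')^2\le8\beta f$. In other words, $\sqrt f$ is Lipschitz with constant $\sqrt{2\beta}$. We compare $R$ with the steepest profile that this allows,
$$R_*(x)=\exp\big(-2\beta\max(x-a,0)^2\big),\qquad a=-\sqrt{\frac\pi{8\beta}} .$$
A computation gives
$$\int_\R(R_*-\chi)\,dx=0,\qquad\int_\R x\,(R_*-\chi)\,dx=\frac{4-\pi}{16\beta}.$$
If $R>R_*$ at some point, that point lies to the right of $a$, and the Lipschitz bound shows that $R>R_*$ at all points further to the right. So there is $x_*$ such that $(x-x_*)(R-R_*)\ge0$ on $\R$. Since $\int(R-R_*)\,dx=0$, it follows that
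$$\frac{2-\beta}{8\beta}-\frac{4-\pi}{16\beta}=\int_\R(x-x_*)(R-R_*)\,dx\ge0 .$$
This says that $\beta\le\pi/2$.

If the assertion for finite $n$ failed, there would be integers $n_j\to\infty$ with $R_{n_j,1}\le1+1/j$ on $[-j,j]$. A further subsequence would converge to a boundary field with $R\le1$.

(ii) For a bulk field, $R\equiv1$ and $B(z,w)=B(z-w)\le1$. Suppose that $B\ge0$. Then $\int B\,dA=1$ by Theorem \ref{T3}(ii), and so
$$\Var\mu(\fii_L)=\frac12\iint\big(\fii_L(z+v)-\fii_L(z)\big)^2B(v)\,dA(z)\,dA(v).$$
Let $\fii\ne0$ be radial. As $L\to\infty$, the integral in $z$ tends to $2|v|^2\int|\d\fii|^2dA$. By Fatou's lemma and Theorem \ref{T4}(ii), $\int|v|^2B\,dA\le1/\beta$. Among functions with $0\le B\le1$ and $\int B\,dA=1$, this moment has the minimum $1/2$, attained only by the indicator of the unit disc. Since $B$ is continuous, we get $1/2<1/\beta$. \qed

\section{Concluding remarks}\label{S7}

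\subsection{Uniqueness of the limit}
From Section \ref{S4} on, we used only the estimates of Section \ref{S2} for the limiting field and Propositions \ref{wardid} and \ref{move}. The potential and the base point enter these only through the values of constants. Full edge universality at a given $\beta$ is thereby reduced to a uniqueness problem for translation invariant fields in a half-plane. For $\beta=1$ and real-analytic $Q$, that problem was solved in \cite{AKM}, and combining its solution with Theorems \ref{T2} and \ref{T4} gives the error function law of \cite{CW,HW} once more.

Simulations indicate that the gas crystallizes near $\beta=70$ \cite{CLWH}. In a crystalline phase, the profile $R$ would presumably depend on the angle between the lattice and the boundary. Our theorems hold regardless of whether such a phase exists.

\subsection{The thresholds}
The constants $\pi/2$ and $2$ in Theorem \ref{T5} come from the method. The computations in \cite{CFTW,CSA} suggest that both phenomena begin at $\beta=1$. We have not been able to treat the remaining ranges.

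\end{document}
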